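# Existence of vectorial and higher-order absolute minimisers in $L^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet problem for $\operatorname{ess\,sup}|D^ku|$, for maps $u:\Omega\subset\mathbb R^n\to\mathbb R^N$ with $n,N\ge2$, has an absolute minimiser. This holds for every order $k$, every proper open set and all data of finite energy. It covers a class of norms that includes the Euclidean and operator norms. We also treat scalar higher-order problems. Consequently, every Lipschitz map from a closed subset of $\mathbb R^n$ to $\mathbb R^N$ has an absolutely minimal Lipschitz extension, and the same holds for $C^{1,1}$ extension of 1-fields. The proof combines convex integration with a unique continuation property for competitors.

## 1. Introduction

### 1.1 The problem

Let $\mathbb S$ be the space of symmetric $k$-linear maps $(\mathbb R^n)^k\to\mathbb R^N$, and let $H$ be a norm on $\mathbb S$. For an open set $U\subset\mathbb R^n$ put
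$$E(u,U)=\operatorname*{ess\,sup}_U H(D^ku).$$
Let $\mathcal W_0(U)$ be the space of $\varphi\in C^{k-1}(\mathbb R^n;\mathbb R^N)$ such that $D^{k-1}\varphi$ is Lipschitz and $\varphi,\dots,D^{k-1}\varphi$ vanish on $\mathbb R^n\setminus U$. For a bounded Lipschitz domain this is the usual space $W^{k,\infty}_0(U;\mathbb R^N)$ of maps with zero boundary data.

We say that $u$ *minimises on $U$* if
$$E(u,U)\le E(u+\varphi,U)\qquad\text{for all }\varphi\in\mathcal W_0(U).$$
It is an *absolute minimiser* in $\Omega$ if it minimises on every open $U\subset\Omega$. We do not require $U$ to be relatively compact, and $U=\Omega$ is allowed.

This notion, due to Aronsson, is the basic solution concept of the calculus of variations in $L^\infty$. Vectorial and higher-order problems, such as the eigenvalue problems of Clark–Katzourakis [5] and Chang–Katzourakis [4], are usually studied by $L^p$ approximation. That method gives global minimisers and PDE systems with measure coefficients. It is not known to give absolute minimisers.

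### 1.2 Previous results

For $N=k=1$, existence and uniqueness go back to Aronsson [1] and Jensen [9]. Existence for general first-order functionals is known when $N=1$ or $n=1$ [2, 10]. Beyond these cases, the main results are as follows.

* Sheffield and Smart [18] constructed vector-valued "tight" extensions on finite graphs and analysed smooth planar maps. They also observed that absolutely minimal extensions need not be unique. Naor and Sheffield [17] treated tree-valued maps.
* Hirn and Le Gruyer [8] constructed approximately absolutely minimal extensions of vector-valued maps and of 1-fields.
* Le Gruyer and Phan [15] obtained absolutely minimal extensions of 1-fields given on a *finite* set, and left the infinite case open.
* Katzourakis and Moser [11] proved existence and uniqueness for functionals that depend on the Hessian only through the Laplacian. See [3] for related results with special dependence on second derivatives.
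* Carano, Katzourakis and Moser [3] proved existence for a weaker notion, in which $\varphi$ must have compact support in $U$. As they point out, their maps are not absolute minimisers.

The 2026 paper [3] records existence of absolute minimisers as open already for $k=1$, $n,N\ge2$, and for $N=1$, $n,k\ge2$. See also Moser [16, §2].

### 1.3 Results

Write $P[\tau^k]=P(\tau,\dots,\tau)$, and write $\tau^k$ for the $k$-th tensor power of $\tau$. Call $H$ a *cross norm* if
$$|P[\tau^k]|\le H(P),\qquad H(a\otimes\tau^k)=|a|$$
for all $P\in\mathbb S$, $a\in\mathbb R^N$ and unit $\tau\in\mathbb R^n$. The Euclidean and operator norms are cross norms. For $k=1$, so is every normalised orthogonally invariant matrix norm.

Throughout the paper we assume one of the following.

* **(A)** $N\ge2$, $n\ge2$, $k\ge1$, and $H$ is any cross norm.
* **(B)** $N=1$, $n\ge3$, $k\ge2$, and $H$ is the Euclidean norm.
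* **(C)** $N=1$, $n\ge2$, $k=2$, and $H$ is the operator norm.

**Theorem 1 (existence).** *Let $\Omega\subsetneq\mathbb R^n$ be open, and let $g\in W^{k,\infty}_{\rm loc}(\Omega;\mathbb R^N)$ satisfy $E(g,\Omega)<\infty$. Then $g+\mathcal W_0(\Omega)$ contains an absolute minimiser.*

The main step is a genericity theorem.

**Theorem 2 (genericity).** *Let $\Omega$ and $g$ be as above, with $\Omega$ connected. Let $\Lambda>0$, and give*
$$X=\{u\in g+\mathcal W_0(\Omega):E(u,\Omega)\le\Lambda\}$$
*the $C^{k-1}_{\rm loc}$ topology. Suppose that each point of $\Omega$ has a neighbourhood on which some member of $X$ has energy less than $\Lambda$. Then every $u$ in a residual subset of $X$ has the following properties, for every nonempty open $U\subset\Omega$:*

1. *$E(u+\varphi,U)=E(u+\varphi,\Omega)$ for all $\varphi\in\mathcal W_0(U)$;*
2. *$E(u,U)=\Lambda$, and $u\notin C^k(U)$.*

*In particular, if $\Lambda$ is the minimal energy, then a generic minimiser is an absolute minimiser.*

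A *1-field* on $A\subset\mathbb R^n$ is a family $f=(f_x)_{x\in A}$ of real affine functions. Following [14], put
$$\Gamma^1(f;A)=\sup_{x\ne y\in A}\ \sup_{a\in\mathbb R^n}\frac{2|f_x(a)-f_y(a)|}{|x-a|^2+|y-a|^2}.$$
We identify a $C^1$ function with its field of first-order Taylor polynomials.

**Corollary 3 (absolutely minimal extensions).** *Let $n\ge2$, and let $A\subset\mathbb R^n$ be closed and nonempty.*

*(a) For $N\ge2$, every Lipschitz $f:A\to\mathbb R^N$ has an extension $u:\mathbb R^n\to\mathbb R^N$ with the same Lipschitz constant such that*
$$\operatorname{Lip}(u;U)=\operatorname{Lip}(u;\partial U)\quad\text{for every open }U\subset\mathbb R^n\setminus A.$$

*(b) Every 1-field with $\Gamma^1(f;A)<\infty$ has an extension $u\in C^{1,1}(\mathbb R^n)$ with $\operatorname{Lip}(\nabla u)=\Gamma^1(f;A)$ such that*
$$\Gamma^1(u;U)=\Gamma^1(u;\partial U)\quad\text{for every open }U\subset\mathbb R^n\setminus A.$$

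Section 8 also gives absolutely minimising eigenfunctions for the problem of [5]. It further gives analytic data on a ball with uncountably many nowhere $C^1$ absolute minimisers.

We do not obtain a canonical solution. In particular, we do not decide whether tight extensions exist, or whether limits of $p$-harmonic maps are absolute minimisers. The scalar planar higher-order problem with the Euclidean norm is also not covered.

### 1.4 Method

Suppose a competitor lowers the energy of $u$ on an open set $V$. We find two obstructions to this.

* If $V$ has small density in a ball where $D^ku$ is nearly constant at all scales and large, then $V$ omits the centre.
* The complement of $V$ propagates through any family of curves along which $D^{k-1}u$ changes faster than the competitor can follow.

A small perturbation of $u$ creates such a family, starting outside $V$ and reaching any prescribed ball. Baire's theorem then handles all sets $V$ at once.

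The corrugations are of Nash–Kuiper type, with Bessel-function loops as in [6]. Category methods for differential inclusions and isometric maps are developed in [7, 12]. The two obstructions are modelled on De Giorgi's iteration and Holmgren's sweeping argument. Section 7 is a transfinite version of the successive removal of maximally stretched sets used on graphs; compare [18].

## 2. Preliminaries

Constants $C$, and those implicit in $O(\varepsilon)$, depend only on $n,N,k,H$. We write $\langle f\rangle_B$ for the mean of $f$ over $B$. We use three standard facts.

**(F1)** If $\varphi\in\mathcal W_0(U)$, then $D^k\varphi=0$ a.e. outside $U$. If $w\in C^{k-1,1}(\mathbb R^n)$ and $w,\dots,D^{k-1}w$ vanish on $\partial U$, then $w\mathbf 1_U\in\mathcal W_0(U)$. In particular, an element of $\mathcal W_0(U)$ can be restricted to a component of $U$.

**(F2)** Let $U\neq\mathbb R^n$. A sequence in $\mathcal W_0(U)$ with uniformly bounded $k$-th derivatives has a subsequence converging in $C^{k-1}_{\rm loc}$ to an element of $\mathcal W_0(U)$. The $k$-th derivatives converge weakly\*. Both $E(u,U')$ and $\langle H(D^ku-A)\rangle_B$, for fixed $A\in\mathbb S$, are lower semicontinuous under this convergence.

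**(F3)** Let $U_i$ be disjoint open sets whose union is not $\mathbb R^n$. If $\varphi_i\in\mathcal W_0(U_i)$ have uniformly bounded $k$-th derivatives, then $\sum\varphi_i\in\mathcal W_0(\bigcup U_i)$.

Fact (F2) follows from Arzelà–Ascoli and convexity, and (F3) follows by applying it to partial sums. By (F2), global minimisers exist, and the space $X$ of Theorem 2 is compact and metrisable.

**Lemma 4 (logarithmic cut-off).** *Let $L$ be a point or a line, and put $d_L=\operatorname{dist}(\cdot,L)$. Let $f$ be smooth on an open set, with $|D^jf|\le C_f\,d_L^{k-j}$ there for $0\le j<k$. For any $\varepsilon,r>0$ there is a smooth $\zeta:\mathbb R^n\to[0,1]$, equal to $1$ near $L$ and to $0$ on $\{d_L\ge r\}$, such that*
$$H\big(D^k(\zeta f)-\zeta D^kf\big)\le\varepsilon.$$

*Proof.* Take a smooth $\omega:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\zeta=\omega(\lambda\log(d_L/r))$ with $0<\lambda\le1$. Then $|D^j\zeta|\le C\lambda d_L^{-j}$ for $1\le j\le k$. Apply the Leibniz rule and take $\lambda$ small. ∎

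## 3. Two obstructions to lowering the energy

Fix $t,\kappa\in(0,1)$, an open ball $G$, and $u\in C^\infty(\overline G;\mathbb R^N)$ with $H(D^ku)\le1$. A *$t$-improvement* of $u$ is a pair $(V,\varphi)$, with $V$ open and $\varphi\in\mathcal W_0(V)$, such that
$$H(D^k(u+\varphi))\le t\quad\text{a.e. in }V\cap G.$$
In this section $(V,\varphi)$ is such a pair. For $B_r(x)\subset G$ define
$$\Theta(x,r)=\frac{|V\cap B_r(x)|}{|B_r|},\qquad \operatorname{Exc}(u;x,r)=\inf_{H(Q)\ge t+\kappa}\big\langle H(D^ku-Q)\big\rangle_{B_r(x)}.$$

**Lemma 5 (density).** *There is $C_0\ge1$, depending only on $n,N,k,H$, such that*
$$\kappa\,\Theta(x,r/2)\le C_0\Big(\Theta(x,r)^{1+1/n}+\operatorname{Exc}(u;x,r)\Big).$$

*Proof.* Write $\Theta=\Theta(x,r)$. We may assume $\Theta<4^{-n}$, since otherwise the claim is trivial for large $C_0$.

Every point of $B_{3r/4}(x)$ then lies within distance $\Theta^{1/n}r$ of $B_r(x)\setminus V$. Since $H(D^k\varphi)\le2$ a.e. in $G$, we get
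$$|D^{k-1}\varphi|\le C\Theta^{1/n}r\,\mathbf 1_V\quad\text{on }B_{3r/4}(x).$$

Let $H(Q)\ge t+\kappa$. Choose a linear functional $\ell$ with $|\ell|\le H$ and $\ell(Q)=H(Q)$. Almost everywhere in $V\cap G$,
$$\ell(D^k\varphi)=\ell(D^k(u+\varphi))-\ell(Q)+\ell(Q-D^ku)\le-\kappa+H(D^ku-Q).$$
By (F1), it follows that
$$\kappa\mathbf 1_V\le-\ell(D^k\varphi)+H(D^ku-Q)\quad\text{a.e. in }G.$$
Multiply by a cut-off that equals $1$ on $B_{r/2}(x)$, is supported in $B_{3r/4}(x)$, and has gradient at most $C/r$. After one integration by parts, the first term on the right contributes at most $C\Theta^{1/n}|V\cap B_r(x)|$. This proves the lemma. ∎

Set $\Theta_0=(\kappa/(2C_0))^n<1$. For every $\sigma\le\Theta_0$, Lemma 5 gives
$$\Theta(x,r)\le\sigma\ \text{ and }\ \operatorname{Exc}(u;x,r)\le\frac{\kappa\sigma}{2C_0}\quad\Longrightarrow\quad\Theta(x,r/2)\le\sigma.\tag{1}$$

For a unit vector $e$, write $Pe=P(e,\cdot,\dots,\cdot)$ and define
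$$H_e(P)=\min\{H(Q):Q\in\mathbb S,\ Qe=Pe\}.$$
This is a seminorm, and $H_e\le H$.

**Lemma 6 (sweeping).** *Let $\Psi:[a_0,a_1]\times[b_0,b_1]\to G$ be $C^1$, with $\partial_1\Psi\neq0$. Put $e=\partial_1\Psi/|\partial_1\Psi|$, and suppose that*
$$H_e(D^ku\circ\Psi)\ge t+\kappa$$
*everywhere. If $\Psi$ maps the bottom side and both vertical sides of the rectangle outside $V$, then it maps the whole rectangle outside $V$.*

*Proof.* Let $W=D^{k-1}\varphi\circ\Psi$. We first show that there are $\lambda,c>0$ such that
$$0<a'-a\le\lambda,\quad\Psi\big((a,a')\times\{b\}\big)\subset V\quad\Longrightarrow\quad|W(a',b)-W(a,b)|\ge c(a'-a).\tag{2}$$

Let $x_0=\Psi(a,b)$ and $e_0=e(a,b)$. By Hahn–Banach there is a linear functional $\mu$ on symmetric $(k-1)$-linear maps such that
$$|\mu(Qe_0)|\le H(Q)\ \text{ for all }Q\in\mathbb S,\qquad\mu(D^ku(x_0)e_0)\ge t+\kappa.$$
We have $\|\mu\|\le C$, because $Q\mapsto Qe_0$ is onto, with a right inverse bounded independently of $e_0$.

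By uniform continuity we can choose $\lambda$, independently of $(a,b)$, so that along the arc
$$\mu(D^ku\,e)\ge t+\tfrac34\kappa,\qquad\mu(Qe)\le t+\tfrac14\kappa\ \text{ whenever }H(Q)\le t.$$
Thus $\mu(D^{k-1}u)$ increases at rate at least $t+\frac34\kappa$ per unit length. On the other hand, $\mu(D^{k-1}(u+\varphi))$ increases at rate at most $t+\frac14\kappa$. To see this, mollify $u+\varphi$ near compact subarcs, which lie in $V\cap G$, and pass to the limit. Hence $\mu(W)$ decreases at rate at least $\kappa/2$ per unit length, which gives (2).

Let $\mathcal B$ be the set of $b$ for which the curve $\Psi(\cdot,b)$ avoids $V$. It is closed and contains $b_0$. We show that it is relatively open.

If $b'\in\mathcal B$, then $W(\cdot,b')=0$, so $|W(\cdot,b)|<c\lambda$ for $b$ near $b'$. Suppose that such a curve meets $V$, and take a maximal interval $(a,a')$ mapped into $V$. Since the vertical sides avoid $V$, we have $W(a,b)=W(a',b)=0$. If $a'-a\le\lambda$, this contradicts (2). Otherwise (2) gives $|W(a+\lambda,b)|\ge c\lambda$, again a contradiction. Hence $\mathcal B=[b_0,b_1]$. ∎

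## 4. Two perturbations

The first perturbation makes $D^ku$ small along a path, while hardly increasing it anywhere.

**Lemma 7.** *Let $\hat H$ be a norm on $\mathbb S$ that is $C^1$ away from $0$. Let $O$ be bounded, open and convex, let $\Pi$ be a two-dimensional linear subspace, and let $p\ne q$ lie in $O\cap\Pi$. For $u\in C^\infty(\overline O;\mathbb R^N)$ and $\varepsilon>0$, there is $\tilde u\in u+C_c^\infty(O;\mathbb R^N)$ such that*

* *$\hat H(D^k\tilde u)\le\hat H(D^ku)+\varepsilon$ in $O$;*
* *$\hat H(D^k\tilde u)<\varepsilon$ on some path from $p$ to $q$ in $O\cap\Pi$.*

*Proof.* **Descent directions.** There is $\vartheta<1$ with the following property. For each $A\ne0$ there are two linearly independent vectors $e\in\Pi$, each admitting a tensor $Q=b\otimes\nu^k$ with
$$\nu\perp e,\qquad\hat H(A+Q)<\vartheta\hat H(A).$$

Indeed, the tensors $b\otimes\nu^k$ span $\mathbb S$. So for some $b$ the polynomial $\nu\mapsto D\hat H(A)(b\otimes\nu^k)$ is nonzero on a dense open set. Choose $\nu_1,\nu_2$ in this set with linearly independent projections onto $\Pi$. Choose nonzero vectors in $\Pi$ perpendicular to $\nu_1$ and to $\nu_2$ respectively. Adding a suitable small multiple of $b\otimes\nu_i^k$ to $A$ strictly decreases $\hat H$. Compactness of the unit sphere and homogeneity give a uniform $\vartheta$.

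It now suffices to prove the following step. If $\hat H(D^ku)<M$ on a path from $p$ to $q$ in $O\cap\Pi$, then a compactly supported perturbation gives the bound $\vartheta M$ on another such path, while increasing $\hat H(D^ku)$ pointwise by an arbitrarily small amount. Finitely many steps prove the lemma.

**Choice of the new path.** Let $O'$ be the component of $\{x\in O\cap\Pi:\hat H(D^ku(x))<M\}$ containing $p$ and $q$. Call a closed segment $I\subset O'$ *good* if there is $Q_I=b_I\otimes\nu_I^k$, with $\nu_I\perp I$, such that
$$\hat H(D^ku+Q_I)\le\hat H(D^ku)\quad\text{and}\quad\hat H(D^ku+Q_I)<\vartheta M\qquad\text{on }I.\tag{3}$$
Near each point of $O'$, all segments in two independent directions are good. Near a zero of $D^ku$ one takes $Q_I=0$.

By connectedness, finitely many good segments join $p$ to $q$. Their union contains a simple polygonal arc from $p$ to $q$, and all its edges are good.

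**Vertices.** At each vertex $x_i$, including $p$ and $q$, let $T_i$ be the Taylor polynomial of $u$ of degree $k-1$. Put
$$u'=u-\sum_i\zeta_i(u-T_i),\qquad\chi=1-\sum_i\zeta_i,$$
where the $\zeta_i$ come from Lemma 4 and have disjoint compact supports in $O$. Then $D^ku'=\chi D^ku$ up to an arbitrarily small uniform error. Also $0\le\chi\le1$, and $\chi$ vanishes near the vertices.

**Edges.** For an edge $I$, let $\pi$ be the orthogonal projection onto its line $L$. Let $\chi_I=\chi\mathbf 1_I$, which is a smooth function on $L$. Put
$$f_I(x)=\frac1{k!}\,\chi_I(\pi x)\,\big(\nu_I\cdot(x-\pi x)\big)^k\,b_I.$$
Near $L$ this satisfies the hypothesis of Lemma 4, and $D^kf_I=\chi_IQ_I$ on $L$.

Add to $u'$ the maps $\zeta_If_I$, with $\zeta_I$ from Lemma 4 and $r$ very small. The sets $\operatorname{supp}\chi_I$ are disjoint and compact, so these maps have disjoint supports in $O$. On the support of $\zeta_If_I$, the new $k$-th derivative is
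$$\chi(\pi x)\big(D^ku(\pi x)+\zeta_I(x)Q_I\big),$$
up to an arbitrarily small error. The first inequality in (3) and convexity give the pointwise bound. The second gives the bound $\vartheta M$ on the arc, where $\zeta_I=1$. ∎

The second perturbation is a corrugation. Let $\psi\in C^\infty(\mathbb R^n)$ have no critical points, and put $\tau=\nabla\psi/|\nabla\psi|$.

In case (A), set $Y=\mathbb R^n$. In cases (B) and (C), set $Y=\{y=0\}$, where $y\in C^\infty(\mathbb R^n)$ and $\nu=\nabla y$ is a unit vector perpendicular to $\tau$ at each point of $Y$.

For $x\in Y$ and $z=z_1+iz_2\in\mathbb C$, define
$$M_x(z)=\begin{cases}(z_1,z_2,0,\dots,0)\otimes\tau^k&\text{in case (A)},\\[2pt] z_1\tau^k+\sqrt k\,z_2\operatorname{sym}(\tau^{k-1}\otimes\nu)&\text{in case (B)},\\[2pt] z_1(\tau\otimes\tau-\nu\otimes\nu)+z_2(\tau\otimes\nu+\nu\otimes\tau)&\text{in case (C)}.\end{cases}$$
Here $\operatorname{sym}$ is the average over permutations. In all three cases,
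$$H(M_x(z))=H_\tau(M_x(z))=|z|.\tag{4}$$
In case (A), this is the cross norm property. In case (B), $M_x$ is an isometry, and the inner product of $Q$ with $M_x(z)$ depends only on $Q\tau$, because $k\ge2$. In case (C), $|M_x(z)e|=|z|$ for every unit $e\in\operatorname{span}(\tau,\nu)$.

**Lemma 8.** *Let $O$ be bounded and open. Let $c:\mathbb R^n\times\mathbb R\to\mathbb C$ be continuous, together with all its derivatives in the second variable $\theta$. Suppose that $c$ vanishes for $x$ outside a compact subset of $O$, that it is $2\pi$-periodic with mean zero in $\theta$, and that $|\partial_\theta^jc|\le\varepsilon$ for $j=0,1,2$.*

*For every $\varepsilon'>0$ there are $\delta>0$ and $\xi\in C_c^\infty(O;\mathbb R^N)$ such that $H(D^k\xi)\le C\varepsilon$ everywhere and*
$$H\Big(D^k\xi(x)-M_x\big(c(x,\psi(x)/\delta)\big)\Big)\le\varepsilon'\qquad\text{for }x\in Y.$$

*Proof.* After mollifying in $x$, we may assume that $c$ is smooth. Let $F_1+iF_2$ be the periodic function of mean zero with $\partial_\theta^k(F_1+iF_2)=c$. Its $\theta$-derivatives up to order $k+2$ are $O(\varepsilon)$.

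Fix $\omega\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and define
$$F(x,\theta,s)=\begin{cases}(F_1,F_2,0,\dots,0)&\text{in case (A)},\\[2pt] F_1+k^{-1/2}\omega(s)\,s\,\partial_\theta F_2&\text{in case (B)},\\[2pt] F_1+\omega(s)\big(s\,\partial_\theta F_2-\tfrac12s^2\partial^2_\theta F_1\big)&\text{in case (C)}.\end{cases}$$
With $y=0$ in case (A), put
$$\xi=\frac{\delta^k}{|\nabla\psi|^k}\,F\Big(x,\frac\psi\delta,\frac{y|\nabla\psi|}{\delta}\Big).$$
Terms involving $\partial_s$ occur only where $|y|$ is at most a fixed multiple of $\delta$. Hence, uniformly as $\delta\to0$,
$$D^k\xi=\sum_{j=0}^k\binom kj\,\partial_\theta^{k-j}\partial_s^jF\otimes\operatorname{sym}\big(\tau^{k-j}\otimes(\nabla y)^j\big)+o(1).$$
For small $\delta$ we have $|\nabla y|\le2$ wherever a term with $j\ge1$ is nonzero. So the sum is $O(\varepsilon)$. On $Y$ we have $s=0$, and the sum equals $M_x(c)$. ∎

## 5. The main construction

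For $\kappa\in(0,1)$, put
$$\sigma=4^{-n}\Theta_0,\qquad d=d(\kappa)=\frac{\kappa\sigma}{2\cdot9^nC_0}.$$

**Proposition 9.** *Let $t,\kappa\in(0,1)$, and let $B,B'$ be balls contained in a ball $G$. Let $u_0\in C^\infty(\overline G;\mathbb R^N)$ and $A\in\mathbb S$ satisfy*
$$\max_{\overline G}H(D^ku_0)<1,\qquad\big\langle H(D^ku_0-A)\big\rangle_{B'}\le d,\qquad H(A)>t+4\kappa.$$
*Then there are maps $u\in u_0+C_c^\infty(G;\mathbb R^N)$, with $|\operatorname{supp}(u-u_0)|$ arbitrarily small and $\max_{\overline G}H(D^ku)<1$, for which no $t$-improvement $(V,\varphi)$ satisfies*
$$B\subset V\quad\text{and}\quad|V\cap B'|\le d|B'|.\tag{5}$$

*Proof.* Let $2R$ be the radius of $B'$. Apply the Hardy–Littlewood weak type inequality, with constant $3^n$, to $H(D^ku_0-A)\mathbf 1_{B'}$. It gives a point $p$ in the concentric ball of radius $R$ such that
$$\big\langle H(D^ku_0-A)\big\rangle_{B_r(p)}\le7^nd\qquad\text{for }0<r\le R.\tag{6}$$
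Put $A_0=D^ku_0(p)$ and $m=H(A_0)$. Since $7^nd\le\kappa$, we have $t+3\kappa<m<1$.

Choose $q\in B\setminus\{p\}$. Take orthonormal coordinates in which $p=0$ and $q=|q|e_2$, and let $\Pi=\operatorname{span}(e_1,e_2)$.

Let $P$ be the tensor $M(m)$ formed with $\tau=e_1$, and with $\nu=e_2$ in case (C). Then $H(P)=m$. Fix $\varepsilon>0$ so small that every $O(\varepsilon)$ term below is less than $\min(\kappa,d,1-m)$.

### Step 1. Creating a region that $V$ must avoid

Since $\dim\mathbb S\ge2$, the sphere $\{H=m\}$ is connected. Choose $A_0,A_1,\dots,A_l=P$ on it with $H(A_j-A_{j-1})\le\varepsilon$, and put $A_j=P$ for $j>l$. Let $T_j$ be the polynomial of degree at most $k$ with $D^kT_j=A_j$ that agrees with $u_0$ to order $k-1$ at $0$.

Fix $\omega\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For small $r_0<R$, put $r_j=2^{-j}r_0$ and
$$u_1=u_0+\omega(x/r_0)(T_0-u_0)+\sum_{j=1}^l\omega(x/r_j)(T_j-T_{j-1}).$$
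If $r_0$ is small enough, then $D^ku_0=A_0+O(\varepsilon)$ on $B_{r_0}$, and
$$D^ku_1=A_j+O(\varepsilon)\quad\text{on }B_{r_j}\setminus B_{r_{j+1}},\qquad j\ge0.$$
In particular, $\max H(D^ku_1)<1$. Summing over annuli gives
$$\big\langle H(D^ku_1-A_j)\big\rangle_{B_{r_j}}\le C\varepsilon\sum_{i\ge0}(i+1)2^{-in}=O(\varepsilon).$$
Using this for $r\le r_0$, and combining it with (6) for $r>r_0$, we obtain
$$\operatorname{Exc}(u_1;0,r)\le(7^n+1)d\qquad\text{for }0<r\le R.\tag{7}$$

Choose $\rho=2^{-i}R$ so small that $D^ku_1=P$ on $B_\rho$. Let $T$ be the open $s$-neighbourhood of the segment $[0,q]$. Take $s\le\rho/8$ so small that $\overline T\subset G$ and $2|T|\le d|B_\rho|$. Define the open set
$$Z=\{x\in B_{3\rho/4}:\operatorname{dist}(x,[0,q])>3\rho/8\}.$$

**Claim.** *Let $u\in u_1+C_c^\infty(T)$ satisfy $H(D^ku)\le1$. Then every $t$-improvement of $u$ satisfying (5) has $V\cap Z=\emptyset$.*

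By (7) and the choice of $T$, we have $\operatorname{Exc}(u;0,r)\le9^nd$ for $\rho\le r\le R$. Also $\Theta(0,R)\le2^nd\le\sigma$. Iterating (1) gives $\Theta(0,\rho)\le\sigma$.

For $x\in Z$, the ball $B_{\rho/4}(x)$ lies in $B_\rho\setminus T$. Thus $D^ku=P$ on that ball, and $\Theta(x,\rho/4)\le4^n\sigma=\Theta_0$. Iterating (1) with zero excess gives $\Theta(x,2^{-j}\rho/4)\le\Theta_0<1$ for all $j$. Since $V$ is open, $x\notin V$. This proves the Claim.

All remaining perturbations will be supported in $T$. Both $r_0$ and $s$ can be taken arbitrarily small, which gives the assertion about supports.

In $\Pi$, consider the rectangle
$$\mathcal R=[-\rho/2,\rho/2]\times[-\rho/2,0].$$
Its bottom and vertical sides lie in $Z\setminus T$. The origin is the midpoint of its top side. We will deform $\mathcal R$ until it reaches $q$, and arrange that Lemma 6 applies.

### Step 2. A channel from $0$ to $q$

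By Lemma 4, there is a cut-off $\zeta$ supported in $B_{s/2}$ such that $u_2=u_1-\zeta P[x^k]/k!$ satisfies
$$D^ku_2=(1-\zeta)P+O(\varepsilon)\quad\text{on }B_\rho.\tag{8}$$
Moreover, $D^ku_2=0$ on some ball $B_{2s'}\subset T$ with $0<s'<|q|$. We still have $\max H(D^ku_2)<1$.

Approximate $H$ by a norm $\hat H\ge H$, of class $C^1$ away from $0$, such that $\max\hat H(D^ku_2)<1$. Apply Lemma 7 in $T\cap\{x_2>0\}$ to the points $s'e_2$ and $q$, with a sufficiently small tolerance.

We obtain $u_3$ with $\max H(D^ku_3)<1$, such that $H(D^ku_3)<\varepsilon$ both on $B_{2s'}$ and on a path in $\Pi\cap T$ from $s'e_2$ to $q$. Hence $0$ and $q$ lie in the same component $\mathcal O$ of
$$\{x\in\Pi\cap T:H(D^ku_3(x))<\varepsilon\}.$$
Since $u_3=u_2$ near $\mathcal R$, formula (8) holds for $u_3$ on $\mathcal R$.

### Step 3. Pushing the rectangle through the channel

Since $\mathcal O$ is a connected open subset of $\Pi$, there is a diffeomorphism $\Phi$ of $\Pi$ with $\Phi(0)=q$ that equals the identity outside a compact set $K\subset\mathcal O$. Put $h=x_2\circ\Phi^{-1}$. Then $\nabla h\ne0$ everywhere, and $h=x_2$ outside $K$.

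The field $\nabla h/|\nabla h|^2$ is smooth and bounded, and its flow increases $h$ at unit speed. For large $b$, the level set $\{h=-b\}$ is a horizontal line disjoint from $K$. The flow therefore identifies $\Pi$ diffeomorphically with the product of this line and $\mathbb R$.

Let $\psi(x)$ be the first coordinate of the point where the trajectory through $x$ meets the line. Then $\psi$ is smooth, $\nabla\psi\ne0$, and $\nabla\psi\perp\nabla h$. The orthonormal frame
$$\Big(\tau=\frac{\nabla\psi}{|\nabla\psi|},\ \frac{\nabla h}{|\nabla h|}\Big)$$
has constant orientation, so it equals $(e_1,e_2)$ outside $K$. The images under $\Phi$ of horizontal lines are tangent to $\tau$.

Extend $h$ and $\psi$ to $\mathbb R^n$, independently of $x_3,\dots,x_n$. Make the following choices.

* In case (A), let $S=\Phi(\mathcal R)$.
* In case (B), let $S=\Phi(\mathcal R)$ and $y=x_3$.
* In case (C), let $S=\Phi([-\rho/2,\rho/2]\times\{0\})$ and $y=h/|\nabla h|$.

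We are then in the setting of Lemma 8, with $q\in S\subset Y$ and $S\subset\mathcal R\cup\mathcal O$. Put $\beta=\min(m,H(D^ku_3))$. We claim that
$$D^ku_3=M_x(\beta)+O(\varepsilon)\quad\text{on }S.\tag{9}$$
On $S\cap\mathcal O$, both $D^ku_3$ and $\beta$ are $O(\varepsilon)$. On $S\setminus\mathcal O\subset\mathcal R$, the frame is the standard one, and (9) follows from (8).

The set
$$S_0=S\cap\big(K\cup\operatorname{supp}(u_3-u_1)\big)$$
is a compact subset of $T$. On $S\setminus S_0$ we have $D^ku_3=P$, and hence $\beta=m$.

### Step 4. Corrugation

We now replace $\beta$ in (9) by a complex function of modulus $m$. Recall that the Bessel function
$$J_0(\alpha)=\frac1{2\pi}\int_0^{2\pi}e^{i\alpha\sin\theta}\,d\theta$$
decreases from $1$ to $0$ on $[0,\alpha_*]$, where $\alpha_*$ is its first zero. On this interval, $\alpha^2\le C(1-J_0(\alpha))$.

Fix an integer $L\ge\varepsilon^{-2}$. Define continuous functions
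$$b_j=\max(\beta,jm/L)\quad(0\le j\le L),\qquad\alpha_j=J_0^{-1}(b_{j-1}/b_j)\in[0,\alpha_*]\quad(1\le j\le L).$$
Then
$$b_j^2\alpha_j^2\le Cb_j(b_j-b_{j-1})\le C\varepsilon^2.\tag{10}$$

Starting with $v_0=u_3$ and $\gamma_0=0$, we construct $v_j\in u_3+C_c^\infty(T)$ and continuous real functions $\gamma_j$ such that $\max H(D^kv_j)<1$ and
$$H\Big(D^kv_j-D^ku_3-M_x(b_je^{i\gamma_j}-\beta)\Big)\le j\varepsilon/L\quad\text{on }S.\tag{11}$$

Suppose this is done for $j-1$. By (4), (9) and (11), there is an open set $O_j$, with $S_0\subset O_j\subset T$, on which $H(D^kv_{j-1})\le m+C\varepsilon$. Here $C$ does not depend on $j$. Choose $\eta_j\in C_c^\infty(O_j;[0,1])$ equal to $1$ on $S_0$, and put
$$c_j(x,\theta)=\eta_j\,e^{i\gamma_{j-1}}\big(b_je^{i\alpha_j\sin\theta}-b_{j-1}\big).$$
This function has mean zero in $\theta$. By (10), it and its first two $\theta$-derivatives are $O(\varepsilon)$. On $S$ the factor $\eta_j$ can be omitted, because the bracket vanishes where $\beta=m$.

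Apply Lemma 8 with $\varepsilon'=\varepsilon/L$ to obtain $\delta_j$ and $\xi_j$. Set
$$v_j=v_{j-1}+\xi_j,\qquad\gamma_j=\gamma_{j-1}+\alpha_j\sin(\psi/\delta_j).$$
Then (11) holds for $j$. On $O_j$ we have $H(D^kv_j)\le m+O(\varepsilon)<1$, and elsewhere nothing has changed. This completes the induction.

Let $u=v_L$. Since $b_L=m$, formulas (9) and (11) give
$$D^ku=M_x(me^{i\gamma_L})+O(\varepsilon)\quad\text{on }S.\tag{12}$$

### Step 5. Conclusion

Suppose that a $t$-improvement $(V,\varphi)$ of $u$ satisfies (5). By the Claim, $V\cap Z=\emptyset$. We show that $q\notin V$, which contradicts $q\in B\subset V$.

*Cases (A) and (B).* By (4) and (12), $H_\tau(D^ku)\ge t+\kappa$ on $\Phi(\mathcal R)$. The map $\Phi$ fixes the bottom and vertical sides of $\mathcal R$, which lie in $Z$. Lemma 6, with $\Psi=\Phi|_{\mathcal R}$, gives $q=\Phi(0)\notin V$.

*Case (C).* By (12), the arc $S$ has a connected open neighbourhood $\mathcal O'$ in $\Pi\cap G$ on which
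$$H_e(D^2u)\ge|D^2u\,e|\ge t+\kappa\quad\text{for every unit }e\in\Pi.$$
Let $Z'$ be the interior of $\mathcal O'\setminus V$ relative to $\Pi$. It is nonempty, since the endpoints of $S$ lie in $Z$.

Let $\Delta\subset\mathcal O'$ be an open disc containing a point $o\in Z'$. Given $x\in\Delta\setminus\{o\}$, choose a unit $e\in\Pi$ perpendicular to $x-o$, and put
$$\Psi(a,b)=o+are+b(1-a^2)(x-o),\qquad(a,b)\in[-1,1]\times[0,1].$$
For small $r>0$, this map takes values in $\Delta$ and sends the bottom and vertical sides into $Z'$. Also $\partial_1\Psi\ne0$. Lemma 6 gives $x=\Psi(0,1)\notin V$.

Thus $\Delta\subset Z'$. It follows that $Z'$ is both open and closed in $\mathcal O'$. Hence $Z'=\mathcal O'$, and $q\notin V$. ∎

## 6. Proof of Theorem 2

By homogeneity, take $\Lambda=1$.

**Smooth maps with energy below $1$.** For every ball $G\Subset\Omega$, the set
$$X_G=\{u\in X:u\text{ is smooth near }\overline G,\ \max_{\overline G}H(D^ku)<1\}$$
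is dense in $X$.

To prove this, take a ball $G'$ with $G\Subset G'\Subset\Omega$. By the hypothesis and compactness, an average of finitely many elements of $X$ gives $u_*\in X$ with $E(u_*,G')<1$. Any $u\in X$ is a limit of the maps $w=(1-s)u+su_*$ as $s\downarrow0$, and these satisfy $E(w,G')<1$.

Let $w_\delta$ be a mollification of $w$, and let $\eta\in C_c^\infty(G';[0,1])$ equal $1$ near $\overline G$. The $k$-th derivative of $w+\eta(w_\delta-w)$ is
$$(1-\eta)D^kw+\eta D^kw_\delta+o(1),$$
uniformly as $\delta\to0$. So these maps lie in $X_G$ for small $\delta$, and they converge to $w$.

**The exceptional sets.** Consider the following countable family of parameters:

* rational $t,\kappa\in(0,1)$;
* $A$ in a fixed countable dense subset of $\mathbb S$, with $H(A)>t+4\kappa$;
* balls $B,B'\subset G\Subset\Omega$ with rational centres and radii.

For each choice, let $d=d(\kappa)$. Let $\mathcal F$ be the set of $u\in X$ such that $\langle H(D^ku-A)\rangle_{B'}\le d$ and such that there are an open set $V$ and $\varphi\in\mathcal W_0(V)$ with
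$$B\subset V\subset\Omega,\qquad|V\cap B'|\le d|B'|,\qquad E(u+\varphi,V)\le t.\tag{13}$$

*Each $\mathcal F$ is closed.* Let $u_j\in\mathcal F$ converge to $u$, with corresponding pairs $(V_j,\varphi_j)$. Since $H(D^k\varphi_j)\le2$, we may assume by (F2) that $\varphi_j\to\varphi\in\mathcal W_0(\Omega)$. Put
$$V=B\cup\{x:(\varphi,\dots,D^{k-1}\varphi)(x)\ne0\}.$$
Then $\varphi\in\mathcal W_0(V)$, and each compact subset of $V$ lies in $V_j$ for large $j$. Inner regularity of measure and lower semicontinuity give (13). The integral condition passes to the limit by (F2).

*Each $\mathcal F$ has empty interior.* Otherwise its interior contains some $u_0\in X_G$. Proposition 9 gives maps $u_j\in X\setminus\mathcal F$ with $|\operatorname{supp}(u_j-u_0)|\to0$. By compactness of $X$, they converge to $u_0$. This is a contradiction.

**Property 1.** We show that any $u\in X$ violating property 1 lies in some $\mathcal F$.

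Suppose that $v=u+\varphi$, with $\varphi\in\mathcal W_0(U)$, satisfies $E(v,U)<E(v,\Omega)$. Since $D^kv=D^ku$ a.e. outside $U$, we have $E(v,\Omega)\le1$. Choose a rational $t$ with
$$E(v,U)<t<E(v,\Omega).$$
Let $V$ be the largest open subset of $\Omega$ with $E(v,V)\le t$. Then $U\subset V\ne\Omega$ and $\varphi\in\mathcal W_0(V)$.

Since $\Omega$ is connected, some rational ball $G\Subset\Omega$ contains a point of $\partial V$. Choose a rational ball $B\subset G\cap V$. By maximality of $V$, we have $E(v,G)>t$. Therefore $H(D^ku)>t$ on a subset of $G\setminus V$ of positive measure.

Choose a point $x_0$ of this subset that is a Lebesgue point of both $D^ku$ and $\mathbf 1_V$. Choose a rational $\kappa>0$ with $H(D^ku(x_0))>t+4\kappa$. Then take $A$ sufficiently close to $D^ku(x_0)$, and take $B'$ to be a rational approximation of a sufficiently small ball centred at $x_0$. With these parameters, $u\in\mathcal F$.

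Thus property 1 holds outside a countable union of closed nowhere dense sets.

**Property 2.** Fix a ball $G\Subset\Omega$, a tensor $A$ with $H(A)<1$, and $\varepsilon>0$. Consider the set of $u\in X$ such that
$$H\big(\langle D^ku\rangle_{B}-A\big)<\varepsilon\quad\text{for some ball }B\subset G.$$
It is open by (F2).

It is also dense. Given $u_0\in X_G$ and $p\in G$, let $T$ be the polynomial with $D^kT=A$ that agrees with $u_0$ to order $k-1$ at $p$. By Lemma 4, we can choose $\zeta$ with arbitrarily small support so that $u_0+\zeta(T-u_0)\in X$. This map has $k$-th derivative $A$ near $p$.

Take a countable intersection of these sets. For generic $u$ and every nonempty open $U$, the means of $D^ku$ over balls in $U$ are then dense in $\{H\le1\}$. Hence $E(u,U)=1$, and $D^ku$ is not continuous on any open set.

Finally, if $\Lambda$ is the minimal energy, property 1 gives
$$E(u+\varphi,U)=E(u+\varphi,\Omega)\ge\Lambda\ge E(u,U).\qquad∎$$

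## 7. Proof of Theorem 1

For a map $u$ of finite energy and a connected open set $\Omega'\subset\Omega$, let $X(u,\Omega')$ be the set of minimisers of $E(\cdot,\Omega')$ in $u+\mathcal W_0(\Omega')$. Call a point of $\Omega'$ *free* if some member of $X(u,\Omega')$ has energy strictly below the minimal value on a neighbourhood of that point.

The free points form an open set. If every point is free, Theorem 2 shows that $X(u,\Omega')$ contains an absolute minimiser in $\Omega'$.

We define maps $u_\alpha$ and open sets $O_\alpha$ for all countable ordinals, starting with $u_0=g$ and $O_0=\Omega$.

*Successor step.* On each component $\Omega'$ of $O_\alpha$, replace $u_\alpha$ by an element of $X(u_\alpha,\Omega')$. If every point of $\Omega'$ is free, choose an absolute minimiser in $\Omega'$. By (F3), these replacements define $u_{\alpha+1}\in u_\alpha+\mathcal W_0(O_\alpha)$. Let $O_{\alpha+1}$ be the union of the sets of free points of the components.

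*Limit step.* For a countable limit ordinal $\lambda$, let $O_\lambda$ be the interior of $\bigcap_{\alpha<\lambda}O_\alpha$. Choose $\alpha_j\uparrow\lambda$, and use (F2) to take $u_\lambda$ as a subsequential limit of $u_{\alpha_j}$.

By induction, the following hold for $\alpha<\beta$:

* **(a)** $O_\beta\subset O_\alpha$, $\ u_\beta-u_\alpha\in\mathcal W_0(O_\alpha)$, and $E(u_\beta,\Omega)\le E(g,\Omega)$;
* **(b)** $u_\beta$ minimises on every component of $O_\alpha$.

Indeed, (b) holds by construction for $\beta=\alpha+1$. At a later successor step, each component being modified lies in a component of $O_\alpha$, and its energy does not increase. By (F1), the boundary data on the components of $O_\alpha$ are unchanged, and their energies do not increase either. At limit steps, (a) and (b) follow from (F2).

There is a countable $\alpha$ with $O_{\alpha+1}=O_\alpha$. Otherwise, for each countable $\alpha$ we could choose a rational ball contained in $O_\alpha$ but not in $O_{\alpha+1}$. These uncountably many balls would be distinct, which is impossible.

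Fix such an $\alpha$ and put $u=u_{\alpha+1}$. Let $U\subset\Omega$ be open and connected. We show that $u$ minimises on $U$.

If $U\subset O_\alpha$, this holds because $u$ was chosen to be an absolute minimiser in every component of $O_\alpha$.

Otherwise, consider the least ordinal $\gamma\le\alpha$ with $U\not\subset O_\gamma$. Since $U$ is open, $\gamma$ is neither zero nor a limit ordinal. Write $\gamma=\beta+1$. Then $U$ lies in a component $\Omega'$ of $O_\beta$ and contains a point that is not free. By (a) and (b), the restriction of $u$ to $\Omega'$ belongs to $X(u_\beta,\Omega')$.

If $E(u+\varphi,U)<E(u,U)$ for some $\varphi\in\mathcal W_0(U)$, then $u+\varphi$ also belongs to $X(u_\beta,\Omega')$. It would show that every point of $U$ is free, a contradiction.

Finally, let $U$ be any open subset of $\Omega$, with components $U_i$. For $\varphi\in\mathcal W_0(U)$, fact (F1) gives
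$$E(u,U)=\sup_iE(u,U_i)\le\sup_iE(u+\varphi,U_i)=E(u+\varphi,U).\qquad∎$$

## 8. Consequences

### 8.1 Proof of Corollary 3

Use the operator norm, with $k=1$ in part (a) and $k=2$ in part (b). Write $[f]_A$ for $\operatorname{Lip}(f;A)$ or $\Gamma^1(f;A)$ respectively.

The theorems of Kirszbraun [13] and Le Gruyer [14] state the following. If $[f]_A$ is finite, then it equals the minimum of $E(w,\mathbb R^n)$ over all $C^{k-1,1}$ extensions $w$ of $f$, and this minimum is attained.

Let $g$ be such a minimal extension. Theorem 1 gives an absolute minimiser $u\in g+\mathcal W_0(\mathbb R^n\setminus A)$. By (F1), it is again a minimal extension of $f$.

Let $U\subset\mathbb R^n\setminus A$ be open and nonempty. Let $w$ be a minimal extension of the data of $u$ on $\partial U$. Since $(w-u)\mathbf 1_U\in\mathcal W_0(U)$,
$$E(u,U)\le E(w,U)\le[u]_{\partial U}.$$
The map $w+(u-w)\mathbf 1_U$ therefore has energy at most $[u]_{\partial U}$ on $\mathbb R^n$. It agrees with $u$ on $U$, so $[u]_U\le[u]_{\partial U}$. The reverse inequality follows by continuity. ∎

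### 8.2 Absolutely minimising eigenfunctions

Let $k=2$, and let $\Omega$ be a bounded Lipschitz domain. Let $\mathcal G\ge0$ be continuous with $\mathcal G(0,0)=0$. When the supremand is a power of $H$, the eigenvalue problem of [5] is equivalent to
$$\text{minimise }E(u,\Omega)\quad\text{subject to}\quad\max_{\overline\Omega}\mathcal G(u,Du)=1,\tag{14}$$
with clamped or hinged boundary conditions.

**Corollary 10.** *Let $u_\infty$ solve (14), and let $x_0\in\overline\Omega$ be a point where $\mathcal G(u_\infty,Du_\infty)=1$. Then (14) has a solution that is an absolute minimiser in $\Omega\setminus\{x_0\}$.*

*Proof.* Take an absolute minimiser $u\in u_\infty+\mathcal W_0(\Omega\setminus\{x_0\})$. It has the same boundary conditions as $u_\infty$, and the same value and gradient at $x_0$. Thus $\max\mathcal G(u,Du)\ge1$, while $E(u,\Omega)\le E(u_\infty,\Omega)$.

The energy $E(u_\infty,\Omega)$ is positive, since an affine map vanishing on $\partial\Omega$ is zero. If the maximum exceeded $1$, some multiple $su$ with $0<s<1$ would satisfy the constraint and have smaller energy than $u_\infty$. Hence $u$ solves (14). ∎

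In the clamped case the exceptional point cannot be omitted, because the only absolute minimiser in $\Omega$ with zero data is $0$.

### 8.3 Irregular absolute minimisers with analytic data

Let $k=1$ and $N=2$, and let $H$ be the Euclidean or operator norm. Let $\Omega$ be the unit ball of $\mathbb R^n$, and take
$$g(x)=(\cos x_1,\sin x_1).$$
The minimal energy is $1$, because $E(g,\Omega)=\operatorname{Lip}(g;\partial\Omega)=1$.

Put $w=1-|x|^2$ and $a=1-w^2/10$. Then $ag=g$ on $\partial\Omega$, and
$$H(D(ag))^2\le a^2+|\nabla a|^2\le1-\tfrac3{100}w^2<1\quad\text{in }\Omega.$$
So Theorem 2 applies with $\Lambda=1$. The set of minimisers is compact and convex and has more than one element, so its residual subsets are uncountable. Hence **these data admit uncountably many absolute minimisers that are not $C^1$ on any open set.**

### 8.4 Minimality on relatively compact subsets

Many authors require minimality only on sets $U\Subset\Omega$. In cases (A)–(C), this weaker condition imposes no restriction that survives uniform limits.

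Let $\Omega$ be connected, let $g$ be any map of finite energy, and apply Theorem 2 with $\Lambda>E(g,\Omega)$. Let $u$ be generic, let $U\Subset\Omega$ be nonempty, and let $\varphi\in\mathcal W_0(U)$. Then
$$E(u+\varphi,U)=E(u+\varphi,\Omega)\ge E(u,\Omega\setminus\overline U)=\Lambda=E(u,U).$$
Since $g\in X$, it follows that **every map of finite energy is a $C^{k-1}_{\rm loc}$ limit of maps with the same boundary data that minimise on every $U\Subset\Omega$.**
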